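\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\qed}{\hfill$\square$}

\begin{document}

\title{Erasing digits in tilings of the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle


\section{Introduction}

A finite set $A\subset\zz$ {\em tiles the integers} if $\zz$ is a disjoint
union of translates of $A$. Such a tiling is always periodic \cite{New}: the
translations form a set $B+M\zz$, where $B$ is finite and each residue class
modulo $M$ contains $a+b$ for exactly one pair $(a,b)\in A\times B$. We denote
this last property by $A\oplus B=\zz/M\zz$.

After a translation, $A$ and $B$ consist of nonnegative integers. Put
\[
A(x)=\sum_{a\in A}x^a,\qquad B(x)=\sum_{b\in B}x^b,\qquad
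J(x)=1+x+\dots+x^{M-1}.
\]
The tiling condition then reads
\begin{equation}\label{tiling}
A(x)B(x)\equiv J(x)\pmod{x^M-1}.
\end{equation}
It follows that $|A|\,|B|=M$, and that for each divisor $d>1$ of $M$ the
cyclotomic polynomial $\Phi_d(x)$ divides $A(x)$ or $B(x)$. Write $S_A$ for the
set of prime powers $s>1$ with $\Phi_s(x)\mid A(x)$. Coven and Meyerowitz
\cite{CM} introduced two conditions:

\medskip
{\it (T1) $|A|=\prod_{s\in S_A}\Phi_s(1)$;}

\medskip
{\it (T2) $\Phi_{s_1\cdots s_h}(x)\mid A(x)$ whenever $s_1,\dots,s_h\in S_A$
are pairwise coprime.}

\medskip\noindent
They showed that a set with both properties tiles the integers, that every tile
satisfies (T1), and that a tile satisfies (T2) when at most two primes divide
its cardinality. The last result rests on a structure theorem of Sands \cite{S}
which is false for three primes \cite{Sz}. Our aim is to give a short proof of
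the following three-prime theorem of Granville, {\L}aba and Wang.

\begin{theorem}\label{three}{\rm\cite{GLW}}
Let $p,q,r$ be distinct primes, and let $A\oplus B=\zz/M\zz$ with
$|A|=p^\alpha q^\beta r^\gamma$ and $|B|=pqr$. If $A(x)$ is divisible by
$\Phi_p(x)$, $\Phi_q(x)$ and $\Phi_r(x)$, then it is also divisible by
$\Phi_{pq}(x)$, $\Phi_{pr}(x)$, $\Phi_{qr}(x)$ and $\Phi_{pqr}(x)$.
\end{theorem}

The argument in \cite{GLW} classifies the possible shapes of $B$ modulo $pqr$
and studies a linear system for each shape (see also the remark at the end of
Section \ref{sec3}). {\L}aba and Londner \cite{LL2}, \cite{LL3} later proved
(T2) for $M=(pqr)^2$. In September 2026, Prajapati \cite{P} proved (T2) for all
tiles, which includes Theorem \ref{three}. That proof splits both factors into
classes modulo a prime, and uses irreducibility over cyclotomic fields to show
that the products of the pieces form $0$--$1$ matrices with a single row or
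column of ones. A descent to a quotient group and the Frobenius identity align
these ``stripes''. This produces a family of tilings of smaller period, from
which the zeros of the original factors are recovered by induction. An
independent proof of (T2), by C.~Li and coauthors, is reported in
\cite[Section 1]{HLW}; we have not seen it and cannot compare it with ours.

We keep $A$ and $M$ fixed, and simplify $B$ by erasing some of the digits of
its elements. For a prime power $s=p^k$ and an integer $u\geq0$, let
$\delta_s(u)\in\{0,\dots,p-1\}$ be the coefficient of $p^{k-1}$ in the base $p$
expansion of $u$. This digit depends only on $u$ modulo $s$. By the Chinese
remainder theorem, the digits $\delta_s$ with $s\mid M$ are independent
coordinates on $\{0,\dots,M-1\}$. Everything will follow from the next result.

\begin{theorem}\label{erase}
Let $A\oplus B=\zz/M\zz$, where $M=p^nm$, $p$ is prime and $p\nmid m$. For
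$b\in B$, define $b^*\in\{0,\dots,M-1\}$ by $b^*\equiv b\pmod m$ and
\[
\delta_s(b^*)=\begin{cases}0&\text{if }s\in S_A,\\
\delta_s(b)&\text{if }s\notin S_A,\end{cases}
\qquad s=p,p^2,\dots,p^n.
\]
Then $B^*=\{b^*:b\in B\}$ also satisfies $A\oplus B^*=\zz/M\zz$.
\end{theorem}

The reason is that, in characteristic $p$, (\ref{tiling}) is a statement about
multiplicities of roots, and Lucas' congruence for binomial coefficients shows
that erasing the digits does not disturb it. There are no cases to distinguish,
no structural analysis of the tiling, and no induction on the period.

Theorem \ref{three} follows in a few lines, since Theorem \ref{erase} lets us
move $B$ into $pqr\zz$. The sizes of $A$ and $B$ play no role, and one more
paragraph recovers the general result.

\begin{theorem}\label{general}{\rm\cite{P}}
Condition (T2) holds for every finite set that tiles the integers.
\end{theorem}

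Several ideas used here come from earlier work. The closest is \cite{P}, where
the residue classes of one factor modulo $p$ are merged, with the help of an
argument in characteristic $p$; this amounts to erasing the lowest digit. The
passage from a congruence modulo $p$ to a tiling by counting is taken from the
proof in \cite[Lemma 3.1]{CM} of Tijdeman's dilation theorem \cite{Tij}, and
when $p\nmid|B|$, Theorem \ref{erase} is a case of that theorem. The set $D$ of
Corollary \ref{standard} is the standard complement of \cite{CM}; for its
relation to (T2) see \cite[Section 3]{LL1}. Detecting multiple roots by sums of
binomial coefficients is familiar in coding theory \cite{CMSS}. What we add is
the use of these multiplicities to prove Theorem \ref{erase} directly.


\section{Proof of Theorem \ref{erase}}

Let $K$ be an algebraic closure of $\zz/p\zz$, and let $U\subset K$ be the set
of roots of $x^m-1$. These roots are simple because $p\nmid m$, so that in
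$K[x]$
\begin{equation}\label{factor}
(x-1)J(x)=x^M-1=(x^m-1)^{p^n}=\prod_{\xi\in U}(x-\xi)^{p^n}.
\end{equation}
For $f\in K[x]$ and $\xi\in U$, let $\ord_\xi f$ be the multiplicity of $\xi$ as
a root of $f$, with $\ord_\xi 0=\infty$. We apply this notation to integer
polynomials by reducing them modulo $p$. The following two conditions on $f$ are
equivalent, since by (\ref{factor}) each says that $f=JW$ for some $W\in K[x]$
with $W(1)\neq0$:
\begin{gather}
f(x)\equiv cJ(x)\pmod{x^M-1}\quad\text{for some }c\in K\setminus\{0\};
\label{congr}\\
\ord_1f=p^n-1,\quad\text{and}\quad\ord_\xi f\geq p^n\ \text{ for all }
\xi\in U\setminus\{1\}.\label{mult}
\end{gather}
By (\ref{tiling}), they hold for $f=AB$. We will show that they hold for
$f=AB^*$, where $B^*(x)=\sum_{b\in B}x^{b^*}$ (with repetitions, should there be
any).

We first find $\ord_1B$. Let $I=\{p,\dots,p^n\}\cap S_A$ and
$I'=\{p,\dots,p^n\}\setminus S_A$. In $\zz[x]$, the product
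$\prod_{s\in I}\Phi_s$ divides $A(x)$ and the product $\prod_{s\in I'}\Phi_s$
divides $B(x)$. If $s=p^k$, then $\Phi_s(x)=(x^s-1)/(x^{s/p}-1)$ reduces modulo
$p$ to $(x-1)^{\phi(s)}$, where $\phi(s)=(p-1)p^{k-1}$. Hence
\[
\ord_1A\geq\sum_{s\in I}\phi(s),\qquad \ord_1B\geq\sum_{s\in I'}\phi(s).
\]
The right sides add up to $p^n-1=\ord_1(AB)$, so both are equalities. The second
one gives the base $p$ expansion of $j=\ord_1B$, and shows that
\begin{equation}\label{j}
j<p^n\quad\text{and}\quad\delta_s(j)=0\ \text{ for all }s\in I.
\end{equation}

Next we compare $B$ with $B^*$. Let $0\leq l<p^n$. Lucas' congruence
\[
\binom{u}{l}\equiv\prod_{s=p,\dots,p^n}\binom{\delta_s(u)}{\delta_s(l)}\pmod p
\]
is obtained by reading off the coefficient of $t^l$ in the identity
$(1+t)^u=\prod_{k\geq1}(1+t^{p^{k-1}})^{\delta_{p^k}(u)}$ in $K[t]$. Apply it
with $u=b$ and $u=b^*$. The factors with $s\in I'$ are the same in both
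products. If $s\in I$ and $\delta_s(l)=0$, both factors are $1$; if $s\in I$ and
$\delta_s(l)>0$, the factor for $b^*$ is $0$. Thus, modulo $p$,
\begin{equation}\label{lucas}
\binom{b^*}{l}\equiv\begin{cases}
\binom{b}{l}&\text{if }\delta_s(l)=0\text{ for all }s\in I,\\[1mm]
0&\text{otherwise.}\end{cases}
\end{equation}
Which alternative occurs depends on $l$, but not on $b$.

Now let $\xi\in U$. Since $b^*\equiv b\pmod m$, we have $\xi^{b^*}=\xi^b$, and so
\[
B\bigl(\xi(1+t)\bigr)=\sum_{l\geq0}t^l\sum_{b\in B}\binom{b}{l}\xi^b,\qquad
B^*\bigl(\xi(1+t)\bigr)=\sum_{l\geq0}t^l\sum_{b\in B}\binom{b^*}{l}\xi^b.
\]
The lowest exponents of $t$ that occur here are $\ord_\xi B$ and $\ord_\xi B^*$.
By (\ref{lucas}), in degrees below $p^n$ the second expansion is obtained from
the first by deleting some terms. By (\ref{j}), the term of degree $j$ is not
deleted. Therefore
\[
\ord_\xi B^*\geq\min(\ord_\xi B,\,p^n)\ \text{ for all }\xi\in U,
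\qquad \ord_1B^*=j=\ord_1B.
\]
It follows that $AB^*$ inherits (\ref{mult}) from $AB$, and so satisfies
(\ref{congr}).

By (\ref{congr}), the number of pairs $(a,b)\in A\times B$ for which $a+b^*$
lies in any given class modulo $M$ is nonzero modulo $p$, hence at least $1$.
There are $M$ classes and only $|A|\,|B|=M$ pairs, so each class is represented
exactly once. This means that the $b^*$ are distinct and that
$A\oplus B^*=\zz/M\zz$. \qed

\bigskip
We will use the theorem in the following form.

\begin{corollary}\label{standard}
If $A\oplus B=\zz/M\zz$, then $A\oplus B'=\zz/M\zz$ for some subset $B'$ of
\[
D=\{0\leq u<M:\ \delta_s(u)=0\text{ for all }s\in S_A\text{ with }s\mid M\}.
\]
\end{corollary}

\noindent{\bf Proof.} Apply Theorem \ref{erase} once for each prime $p\mid M$.
The step at $p$ changes neither $A$ nor the residues of the elements of $B$
modulo $m$, so the digits erased at earlier steps remain zero. \qed


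\section{The tiling results}\label{sec3}

\noindent{\bf Proof of Theorem \ref{three}.} Let $N=pqr$, which divides $M$, and
take $B'$ from Corollary \ref{standard}. Since $p,q,r\in S_A$, each $b\in B'$ has
$\delta_p(b)=\delta_q(b)=\delta_r(b)=0$, that is, $N\mid b$. Fix an integer $v$.
The $M/N$ residues modulo $M$ that are congruent to $v$ modulo $N$ are then
represented, once each, by the sums $a+b$ with $a\in A$, $a\equiv v\pmod N$ and
$b\in B'$. So the number of such $a$ is $M/(N|B'|)=|A|/N$, whatever the value of
$v$. In other words,
\[
A(x)\equiv\frac{|A|}{N}\,(1+x+\dots+x^{N-1})\pmod{x^N-1}.
\]
Hence $\Phi_d(x)\mid A(x)$ for every divisor $d>1$ of $N$, in particular for
$d=pq$, $pr$, $qr$ and $pqr$. \qed

\bigskip
\noindent{\bf Proof of Theorem \ref{general}.} By periodicity,
$A\oplus B=\zz/M\zz$ for some $B$ and $M$. Since $S_A$ is finite and any multiple
of a period is a period, we may assume that every $s\in S_A$ divides $M$. Let $T$
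be the set of prime powers $s>1$ with $s\mid M$ and $s\notin S_A$, and take
$B'\subset D$ from Corollary \ref{standard}. An element of $D$ is specified by a
free choice of its digits $\delta_s$, $s\in T$, so that
$|D|=\prod_{s\in T}\Phi_s(1)$. This number divides $|B'|$, because
$\prod_{s\in T}\Phi_s$ divides $B'(x)$ in $\zz[x]$. Thus $B'=D$.

Let $s_1,\dots,s_h\in S_A$ be pairwise coprime, $h\geq1$, and let $\zeta$ be a
complex root of unity of order $s_1\cdots s_h$. Write
$\zeta=\prod_{p\mid M}\zeta_p$, where the order of $\zeta_p$ is either $1$ or a
power of $p$ that belongs to $S_A$. Summing over each free digit separately, we
get
\[
\sum_{u\in D}\zeta^u=\prod_{p^k\in T}\ \sum_{i=0}^{p-1}\zeta_p^{\,ip^{k-1}}
=\prod_{p^k\in T}\Phi_{p^k}(\zeta_p)\neq0,
\]
since no $\zeta_p$ has its order in $T$. Evaluating (\ref{tiling}) at $\zeta$,
with $D$ in place of $B$, now gives $A(\zeta)=0$. Hence
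$\Phi_{s_1\cdots s_h}(x)\mid A(x)$. \qed

\bigskip
\noindent{\bf Remark.} We have used nothing from \cite{GLW}, where the proof
appears to be incomplete as written. In the fifth of the eight equations that
open Case 2 there, the term $(Y+Z)\alpha_1$ should be $Y\alpha_r+Z\alpha_q$, and
several of the others need similar changes. The corrected equations use no
consequence of the tiling except that $\Phi_d\mid AB$ for $d\mid pqr$, $d>1$. In
Case 2b, where $\Phi_{pqr}$ divides $B(x)$, they therefore hold whether or not
$\Phi_{pqr}$ divides $A(x)$.


\end{document}
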